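\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Om}{\Omega}
\newcommand{\ep}{\epsilon}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title{A comparison estimate for $p$-Laplace equations in an arbitrary norm and sharp Lipschitz bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Solutions of uniformly elliptic $p$-Laplace type equations are locally Lipschitz when the datum lies in the Lorentz space $L^{n,1}$. We find the optimal counterpart of this fact for minimizers of $\int \frac1p H(\nabla u)^p-fu$ when the norm $H$ is allowed to have corners and flat parts. For every norm, every $p>1$ and every $n\geq 2$, data in $L^{n,n/(2n-1)}$ give locally Lipschitz minimizers. If $H$ has a modulus of convexity of power type $s\geq 2$, the second index improves to $ns/(ns+(n-1)(s-2))$. All of these indices are sharp. In particular, the $L^{n,1}$ criterion holds for the orthotropic $p$-Laplacian if and only if $p\leq 2$, and gradient bounds by Riesz potentials fail for this operator when $p>2$. The main tool is a comparison estimate, obtained by carrying out the one-directional integration of Nguyen and Phuc along a stress field.
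\end{abstract}

\tableofcontents

\section{Introduction and main results}

The subject of this paper is the quasilinear equation
\begin{equation}\label{eq}
-\dv(A(\nabla u))=f,\qquad A=DF,\qquad F(\xi)=\tfrac1p H(\xi)^p,
\end{equation}
in an open set $\Om\subset\RR^n$, $n\geq2$. Here $1<p<\infty$, $f\in L^n_{\rm loc}(\Om)$, and $H$ is a norm on $\RR^n$. We fix $\Lambda\geq1$ such that
\begin{equation}\label{Lam}
\Lambda^{-1}|\xi|\leq H(\xi)\leq\Lambda|\xi|,\qquad \xi\in\RR^n.
\end{equation}
Since $H$ need not be differentiable, a \emph{solution} of \eqref{eq} will mean a function $u\in W^{1,p}_{\rm loc}(\Om)$ such that
$$\int_B F(\nabla u)\,dx\leq\int_B \big[F(\nabla u+\nabla\varphi)-f\varphi\big]\,dx$$
for all balls $B\Subset\Om$ and all $\varphi\in W^{1,p}_0(B)$. When $F\in C^1$, this is the usual notion of weak solution. The Euclidean norm gives the $p$-Laplacian, while the $\ell^p$ norm gives the orthotropic equation
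\begin{equation}\label{ortho}
-\sum_{i=1}^n\partial_i\big(|\partial_iu|^{p-2}\partial_iu\big)=f.
\end{equation}
Polyhedral norms, such as those of $\ell^1$ and $\ell^\infty$, are also admitted.

We ask for the best condition on $f$ under which $\nabla u$ is locally bounded. To state the answer, let $f^*$ be the decreasing rearrangement of $|f|$, extended by zero outside the set under consideration. Put
$$f^{**}(\tau)=\frac1\tau\int_0^\tau f^*,\qquad \Phi_f(t)=t\,f^{**}(t^n),\qquad
\|f\|_{L^{n,q}}=\Big(\int_0^\infty\Phi_f(t)^q\,\frac{dt}{t}\Big)^{1/q}.$$
For $0<q<\infty$, the last expression is equivalent to the usual Lorentz quasi-norm, which is defined with $f^*$ in place of $f^{**}$.

We call $H$ \emph{regular} if, away from the origin, it is smooth and $D^2(H^2)$ is positive definite. For such norms the following is known.

\begin{theorem}[\cite{DM2,KM1,DZ,NP}]\label{known}
Let $H$ be regular and let $u\in C^1(\Om)$ solve \eqref{eq}. Then for $B_R(x_0)\subset\Om$,
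\begin{equation}\label{Riesz}
|\nabla u(x_0)|\leq C\Big(\int_0^R\frac{\|f\|_{L^1(B_t(x_0))}}{t^{n-1}}\frac{dt}{t}\Big)^{\frac1{p-1}}+C\fint_{B_R(x_0)}|\nabla u|\,dx .
\end{equation}
\end{theorem}

The Riesz potential in \eqref{Riesz} is bounded when $f\in L^{n,1}$. This gives the Lipschitz part of the so-called nonlinear Stein theorem; see also \cite{St,CM,DM1,KM2}. However, the constant $C$ depends on the ratio of the largest to the smallest eigenvalue of $D^2F$. That ratio is unbounded for \eqref{ortho} whenever $p\neq2$. The $L^{n,1}$ theory of nonuniformly elliptic problems in \cite{BM,BS} does not apply either, as it requires the ratio to be controlled by a function of $|\xi|$ for large $|\xi|$.

Much less is known without such a control. Fonseca and Fusco \cite{FF} proved Lipschitz bounds for $f=0$ and nonsmooth integrands that are as convex as $|\xi|^p$. Their result covers \eqref{ortho} with $p<2$ and $f=0$. For $p>2$, Lipschitz bounds for \eqref{ortho} were obtained by Bousquet, Brasco, Leone and Verde \cite{BBLV}, who allow data in suitable Sobolev spaces, and by Demengel \cite{De} for bounded data; see also \cite{BB}. To our knowledge, the optimal Lorentz condition for \eqref{ortho} has not been determined for any $p\neq2$. For a general norm, we do not know of an interior Lipschitz bound in the literature even when $f=0$.

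We solve both problems here. The answer depends only on the convexity of $H$, which we measure as follows.

\begin{definition}
Let $2\leq s<\infty$. The norm $H$ is \emph{$s$-convex}, with constant $c_0\in(0,1]$, if
\begin{equation}\label{sconv}
H\Big(\frac{\xi+\eta}2\Big)^s+c_0H\Big(\frac{\xi-\eta}2\Big)^s\leq\frac{H(\xi)^s+H(\eta)^s}{2},\qquad \xi,\eta\in\RR^n.
\end{equation}
Every norm is said to be \emph{$\infty$-convex}.
\end{definition}

Condition \eqref{sconv} says that the modulus of convexity of $H$ is of power type $s$. The $\ell^s$ norm is $\max\{s,2\}$-convex for $1<s\leq\infty$; see \cite{BCL}. With $1/\infty=0$, we set
\begin{equation}\label{theta}
\theta=\theta(n,s)=\frac{n}{1+2(n-1)(1-1/s)},\qquad \gamma=2\theta-1\in(0,1].
\end{equation}
Thus $\theta(n,2)=1$ and $\theta(n,\infty)=\frac{n}{2n-1}$. Throughout, $\lesssim$ stands for an inequality with a constant depending only on $n,p,\Lambda,s,c_0$.

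\begin{theorem}\label{main}
Let $H$ be an $s$-convex norm, $2\leq s\leq\infty$, and let $u$ be a solution of \eqref{eq} with $f\in L^{n,\theta}_{\rm loc}(\Om)$. Then $u$ is locally Lipschitz, and for concentric balls $B_{R/2}\subset B_R\Subset\Om$ and any $c\in\RR$,
\begin{equation}\label{mainest}
\|\nabla u\|_{L^\infty(B_{R/2})}\lesssim\frac1R\fint_{B_R}|u-c|\,dx+\|f\|_{L^{n,\theta}(B_R)}^{\frac1{p-1}}.
\end{equation}
In particular, $f\in L^{n,\frac{n}{2n-1}}_{\rm loc}(\Om)$ is sufficient for every norm.
\end{theorem}

No smoothness of $H$ is assumed, and the plane is included without any logarithmic loss. The index $\theta$ cannot be increased.

\begin{theorem}\label{sharp}
Let $n\geq2$, $1<p<\infty$ and $1<s\leq\infty$, and let $H$ be the $\ell^s$ norm. There are a compactly supported function $f$, belonging to $L^{n,q}(\RR^n)$ for all $q>\theta(n,\max\{s,2\})$, and a solution $u$ of \eqref{eq} in $\RR^n$ whose gradient is unbounded in every neighborhood of the origin.
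\end{theorem}

The proof of Theorem \ref{known} compares $u$ with solutions of the homogeneous equation and uses their $C^{1,\alpha}$ regularity. This route is closed for a general norm. For instance, if $H$ is the $\ell^\infty$ norm, then $x_1+\psi(x_2)$ solves \eqref{eq} with $f=0$ for every Lipschitz $\psi$ with $|\psi'|\leq1$. We compare $u$ instead with a function that is a strict supersolution wherever it lies below $u$, and a strict subsolution wherever it lies above. The estimate we need is the following.

\begin{theorem}\label{comp}
Let $H$ be regular and $s$-convex, and let $B=B_\rho(x_0)$. Let $u$ be a Lipschitz solution of \eqref{eq} in $B$, with $H(\nabla u)\leq1$ and $\Phi_f\leq1$. Let $v$ be a Lipschitz function on $\RR^n$ with $H(\nabla v)\leq1$ such that, for some $\lambda>0$,
\begin{equation}\label{super}
-\dv(A(\nabla v))\geq\lambda\quad\text{and}\quad H(\nabla v)\geq\tfrac18\qquad\text{in } U:=\{x\in B: v(x)<u(x)\}.
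\end{equation}
There is $C_0=C_0(n,p,\Lambda)$ such that, if $\lambda\rho\geq C_0$, then
\begin{equation}\label{compest}
u(x_0)-v(x_0)\lesssim(\lambda^n\rho)^{-\frac1{n-1}}+\int_{\{t>0\,:\,f^{**}(t^n)\geq\lambda\}}\Phi_f(t)^\gamma\,dt .
\end{equation}
\end{theorem}

The idea behind \eqref{compest} comes from the work of Nguyen and Phuc \cite[Section 2]{NP} on singular $p$-Laplace equations with measure data. They test with truncations of the difference of two solutions, so that only the total mass of the datum appears. They then recover the truncation by integrating its derivative in one coordinate direction, and ask very little of the other $n-1$ variables.

In our setting there is always exactly this kind of asymmetry. Homogeneity makes the equation nondegenerate in the direction of the stress $A(\nabla v)$, whatever the norm is, while the remaining directions may be completely degenerate. We therefore perform the one-directional integration along the stress (Lemma \ref{slice}). This step is responsible for the sharp index. With the isotropic Sobolev inequality in its place, the same proof gives only $\frac{s}{2(s-1)}$, which is smaller than $\theta$ for $s>2$.

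Some classical tools enter as well. The level set argument is in the tradition of De Giorgi and Talenti \cite{Ta}. The function $v$ is constructed in Lemma \ref{repl}, where we use comparison with translates and the two-point maximum principle of \cite{IL,AC}. The device that keeps $\nabla v$ away from zero is inspired by the auxiliary equations of Jensen \cite{Je}.

We now list two consequences. First, taking $s=p$ in Theorem \ref{sharp} and $s=\max\{p,2\}$ in Theorem \ref{main}, we obtain the complete picture for the orthotropic equation.

\begin{corollary}\label{corortho}
Let $0<q<\infty$. All solutions of \eqref{ortho} with data in $L^{n,q}_{\rm loc}$ are locally Lipschitz if and only if
$$q\leq1\quad\text{when } 1<p\leq2,\qquad\qquad q\leq\frac{np}{np+(n-1)(p-2)}\quad\text{when } p>2.$$
For $p>2$, there is a solution with locally unbounded gradient whose datum has a bounded Riesz potential. Thus \eqref{Riesz} does not hold for \eqref{ortho}.
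\end{corollary}

Second, we obtain a gradient estimate of Cheng--Yau type that is free of any curvature assumption on $H$. By \cite{DT}, a nonnegative solution in $B_{2R}$ with $f=0$ satisfies $\sup_{B_R}u\leq C(n,p,\Lambda)\inf_{B_R}u$. Together with \eqref{mainest} for $s=\infty$, this gives the following.

\begin{corollary}
Let $H$ be any norm, and let $u\geq0$ solve \eqref{eq} in $B_{2R}$ with $f=0$. Then $|\nabla u|\leq C(n,p,\Lambda)\,u/R$ a.e.\ in $B_{R/2}$.
\end{corollary}

\section{Comparison estimates}

In this section $H$ is regular and $s$-convex. Regularity is used only qualitatively, through the following standard facts. The dual norm $H^\circ(z)=\max_{H(\xi)\leq1}z\cdot\xi$ is $C^1$ away from the origin, and
\begin{equation}\label{dual}
H(DH^\circ(z))=1,\qquad DH(DH^\circ(z))=z/H^\circ(z).
\end{equation}
If $-\dv(A(\nabla v))=h\in L^\infty$, then $v\in C^{1,\alpha}_{\rm loc}$, with local bounds in terms of $H$, $\|h\|_{L^\infty}$ and $\|v\|_{L^\infty}$; see \cite{Di,To}. If moreover $h$ is H\"older continuous, then $v$ is $C^2$ in $\{\nabla v\neq0\}$ by Schauder theory.

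We shall also use that
\begin{equation}\label{Phi}
\int_E|f|\,dx\leq|E|^{1-\frac1n}\,\Phi_f(|E|^{\frac1n}),\qquad \Phi_f(t)\geq\frac t\tau\,\Phi_f(\tau)\quad\text{for } t\leq\tau .
\end{equation}
The second inequality implies $\sup\Phi_f\lesssim\|f\|_{L^{n,\theta}}$.

Our first lemma separates the direction of the stress from the others.

\begin{lemma}\label{mono}
Let $H(\xi)\leq1$ and $\frac18\leq H(\eta)\leq1$, and put $\cD=(A(\xi)-A(\eta))\cdot(\xi-\eta)$. Then
$$|A(\eta)\cdot(\xi-\eta)|\lesssim\cD^{1/2},\qquad |\xi-\eta|\lesssim\cD^{1/s},$$
where $\cD^{1/s}=1$ if $s=\infty$.
\end{lemma}

\begin{proof}
Let $a=H(\xi)$, $b=H(\eta)$ and $\nu=DH(\eta)$. Then $A(\eta)=b^{p-1}\nu$, $\nu\cdot\eta=b$ and $0\leq a-\nu\cdot\xi\leq2$. By the convexity of $F$,
\begin{align*}
\cD&\geq F(\xi)-F(\eta)-A(\eta)\cdot(\xi-\eta)\\
&=\Big[\frac{a^p}p-\frac{b^p}p-b^{p-1}(a-b)\Big]+b^{p-1}(a-\nu\cdot\xi)\gtrsim(a-b)^2+(a-\nu\cdot\xi).
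\end{align*}
Since $\nu\cdot(\xi-\eta)=(a-b)-(a-\nu\cdot\xi)$, the first bound follows.

The second bound is obvious if $s=\infty$ or $a=0$. Otherwise let $\hat\xi=\xi/a$ and $\hat\eta=\eta/b$. By \eqref{sconv},
$$1+\nu\cdot\hat\xi\leq H(\hat\xi+\hat\eta)\leq2-cH(\hat\xi-\hat\eta)^s,\qquad c=c(s,c_0)>0.$$
As $a\geq a^s$, this gives $a-\nu\cdot\xi\geq cH(\xi-a\hat\eta)^s$. We conclude by noting that $H(\xi-\eta)\leq H(\xi-a\hat\eta)+|a-b|$ and $|a-b|^s\leq(a-b)^2$.
\end{proof}

Next comes the one-directional integration. When $H$ is Euclidean and $v=x_n$, inequality \eqref{slab} below is what one gets by integrating $\partial_nG$ along vertical lines.

\begin{lemma}\label{slice}
Let $v$ be Lipschitz on $\RR^n$ with $H(\nabla v)\leq1$. Suppose that, in an open set $U$, we have $H(\nabla v)\geq\frac18$ a.e.\ and $\mu=-\dv(A(\nabla v))$ is a nonnegative measure. Let $G$ be Lipschitz with compact support in $U$ and $0\leq G\leq1$, and put
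$$X=\int|A(\nabla v)\cdot\nabla G|\,dx+\int G\,d\mu .$$
Then
$$|\{G=1\}|\lesssim X^{\frac1{n-1}}\int|\nabla G|\,dx .$$
\end{lemma}

\begin{proof}
For $a\in\RR$ and $\ell>0$, test the equation for $v$ with $G\min\{(v-a)_+,\ell\}$. Since $A(\nabla v)\cdot\nabla v=H(\nabla v)^p\geq8^{-p}$ in $U$, we get
\begin{equation}\label{slab}
\int_{\{a<v<a+\ell\}}G\,dx\leq8^p\,\ell X .
\end{equation}
In particular, $G=0$ if $X=0$, so we may assume $X>0$. The oscillation of $v$ on a cube $Q$ of side $\ell$ is at most $\Lambda\sqrt n\,\ell$. Hence \eqref{slab} gives
$$G_Q:=\fint_QG\,dx\leq C\ell^{1-n}X .$$
Choose $\ell=(2CX)^{1/(n-1)}$, so that $G_Q\leq\frac12$, and tile $\RR^n$ by such cubes. By Poincar\'e's inequality,
$$|\{G=1\}|\leq2\sum_Q\int_Q|G-G_Q|\,dx\lesssim\ell\int|\nabla G|\,dx. \qedhere$$
\end{proof}

With these two lemmas we can prove the comparison estimate.

\begin{proof}[Proof of Theorem \ref{comp}]
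Write $B_t=B_t(x_0)$, $\Phi=\Phi_f$, and
$$w=u-v,\qquad \sigma=A(\nabla v),\qquad \cD=(A(\nabla u)-\sigma)\cdot\nabla w\geq0 .$$
By \eqref{super}, $\mu=-\dv\sigma$ is a measure in $U$ with $d\mu\geq\lambda\,dx$. For every Lipschitz $G$ with compact support in $U$,
\begin{equation}\label{weak}
\int(A(\nabla u)-\sigma)\cdot\nabla G\,dx+\int G\,d\mu=\int fG\,dx .
\end{equation}

\emph{Step 1: the set $U$ is small.} Let $V(t)=|U\cap B_t|$. For $t+h\leq\rho$, take $\zeta\in C_0^\infty(B_{t+h})$ with $0\leq\zeta\leq1$, $\zeta=1$ on $B_t$ and $|\nabla\zeta|\leq2/h$. Use $G=\zeta\min\{1,(w-\ep)_+/\ep\}$ in \eqref{weak}, drop the term containing $\cD$, and let $\ep\to0$. Since $|A(\nabla u)-\sigma|\leq2\Lambda$ and $\Phi\leq1$, we find from \eqref{Phi} that
$$\lambda V(t)\leq V(t+h)^{1-\frac1n}+4\Lambda h^{-1}V(t+h).$$
With $h=16\Lambda/\lambda$, Young's inequality gives $V(t)\leq\frac12V(t+h)+C\lambda^{-n}$. We iterate this $N=\lfloor\rho/(2h)\rfloor$ times, starting from $t=\rho/2$. As $\rho\leq2h(N+1)$, we obtain
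\begin{equation}\label{small}
V(\rho/2)\leq C2^{-N}\rho^n+C\lambda^{-n}\leq C\lambda^{-n}.
\end{equation}

\emph{Step 2: localization.} Let $\ell=C_1(\lambda^n\rho)^{-1/(n-1)}$ and $\kappa=2\Lambda\ell$. Once $C_1$ is fixed, we choose $C_0$ so that $\lambda\rho\geq C_0$ implies $\ell\leq\rho/8$.

Suppose that each sphere $\partial B_{2i\ell}$, $1\leq i\leq\rho/(8\ell)$, contains a point where $w>\kappa$. Since $|\nabla w|\leq2\Lambda$, the set $U\cap B_{\rho/2}$ then contains at least $\rho/(16\ell)$ disjoint balls of radius $\ell$. This contradicts \eqref{small} if $C_1$ is large. Hence $w\leq\kappa$ on $\partial B_{t_*}$ for some $0<t_*\leq\rho/4$. The function
$$W=(w-2\kappa)_+\mathbf 1_{B_{t_*}}$$
is therefore Lipschitz with compact support in $U$, and $w(x_0)\leq2\kappa+\sup W$.

\emph{Step 3: level sets of $W$.} Let $S(k)=|\{W>k\}|$ for $k\geq0$. We may assume $S(0)>0$. Fix $k$ with $S(k)>0$, and write $S(k)=\tau^n$ and $\phi=\Phi(\tau)$. Using
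$$G=\ep^{-1}\min\{(W-k)_+,\ep\}$$
in \eqref{weak}, we get
\begin{equation}\label{energy}
\frac1\ep\int_{\{k<W<k+\ep\}}\cD\,dx+\int G\,d\mu\leq\int_{\{W>k\}}|f|\,dx\leq\tau^{n-1}\phi .
\end{equation}
Taking $k=0$ and letting $\ep\to0$, we see that
\begin{equation}\label{tau0}
f^{**}(\tau_0^n)\geq\lambda,\qquad\text{where }\tau_0=S(0)^{1/n}.
\end{equation}
In particular, $\Phi$ is positive.

Now take $\ep=K\tau\phi^\gamma$, with $K\geq1$ to be chosen. Lemma \ref{mono}, H\"older's inequality and \eqref{energy} give
\begin{align*}
\int|\sigma\cdot\nabla G|\,dx&\lesssim\ep^{-1}(\ep\tau^{n-1}\phi)^{\frac12}\,\tau^{\frac n2}\leq\tau^{n-1}\phi^{\frac{1-\gamma}2},\\
\int|\nabla G|\,dx&\lesssim\ep^{-1}(\ep\tau^{n-1}\phi)^{\frac1s}\,\tau^{n(1-\frac1s)}\leq K^{-\frac12}\tau^{n-1}\phi^{\frac1s-\gamma(1-\frac1s)}.
\end{align*}
Also $\int G\,d\mu\leq\tau^{n-1}\phi^{(1-\gamma)/2}$, because $\phi\leq1$. Thus, by Lemma \ref{slice},
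$$S(k+\ep)\lesssim K^{-\frac12}\,\tau^n\,\phi^{\frac{1-\gamma}{2(n-1)}+\frac1s-\gamma(1-\frac1s)} .$$
By \eqref{theta} we have $\gamma=\frac{1+2(n-1)/s}{1+2(n-1)(1-1/s)}$, so the exponent of $\phi$ is zero. We can therefore fix $K$ such that
$$S(k+K\tau\Phi(\tau)^\gamma)\leq2^{-n}S(k).$$

Starting from $k_0=0$, define $\tau_i=S(k_i)^{1/n}$ and $k_{i+1}=k_i+K\tau_i\Phi(\tau_i)^\gamma$, stopping if $\tau_i=0$. Then $\tau_{i+1}\leq\tau_i/2$, and \eqref{Phi} yields
$$\sup W\leq K\sum_i\tau_i\Phi(\tau_i)^\gamma\lesssim\sum_i\int_{\tau_i/2}^{\tau_i}\Phi^\gamma\,dt\leq\int_0^{\tau_0}\Phi^\gamma\,dt .$$
In view of \eqref{tau0} and Step 2, this proves \eqref{compest}.
\end{proof}

It remains to produce the comparison function. If the slope of $u$ is at most $L$ on scales larger than $r$, the next lemma provides a function $v$ whose slope is only slightly larger than $L$ on all scales.

\begin{lemma}\label{repl}
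Let $B$ be a ball, $r,\lambda>0$ and $\frac14\leq L\leq1$. Put $\omega(t)=\min\{t,L\max\{t,r\}\}$, and suppose that
$$u(x)-u(y)\leq\omega(H^\circ(x-y)),\qquad x,y\in\overline B .$$
Then there is a Lipschitz function $v$ on $\RR^n$ such that
\begin{enumerate}
\item[\rm(i)] $H(\nabla v)\leq\min\{1,L+C(p)\lambda r\}$ a.e.;
\item[\rm(ii)] $H(\nabla v)\geq\frac18$ a.e.\ in $B\cap\{v\neq u\}$;
\item[\rm(iii)] $-\dv(A(\nabla v))\geq\lambda$ in $B\cap\{v<u\}$, and $-\dv(A(\nabla v))\leq-\lambda$ in $B\cap\{v>u\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: an auxiliary periodic problem.} The function $\omega$ is nondecreasing and $\omega(t)/t$ is nonincreasing, so $\omega$ is subadditive. For $P>0$ set
$$g(x)=\min\{u(y)+\omega(H^\circ(x-y-Pi)):\ y\in\overline B,\ i\in\mathbb Z^n\}.$$
Then $g$ is $P\mathbb Z^n$-periodic, and $g(x+y)-g(x)\leq\omega(H^\circ(y))$. We fix $P$ so large that $g=u$ on $\overline B$, and let $\mathbb T=\RR^n/P\mathbb Z^n$.

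For each integer $k\geq\lambda$, choose a Lipschitz function $a_k:[0,\infty)\to[\lambda,k]$ with $a_k=k$ on $[0,\frac18]$ and $a_k=\lambda$ on $[\frac14,\infty)$. We claim that there is $v_k\in C^{1,\alpha}(\mathbb T)$ with
\begin{equation}\label{aux}
-\dv(A(\nabla v_k))=h_k:=a_k(H(\nabla v_k))\tanh(k(g-v_k)).
\end{equation}
Indeed, given $z\in C^1(\mathbb T)$, the strictly convex and coercive functional
$$v\mapsto\int_{\mathbb T}\Big[F(\nabla v)+\frac{a_k(H(\nabla z))}k\log\cosh(k(g-v))\Big]dx$$
has a unique minimizer $\mathcal S(z)\in W^{1,p}(\mathbb T)$. By truncation, $\min g\leq\mathcal S(z)\leq\max g$. The right-hand side of the Euler--Lagrange equation is bounded by $k$, so $\mathcal S(z)$ is bounded in $C^{1,\alpha}(\mathbb T)$ independently of $z$. By compactness and uniqueness, $\mathcal S$ is continuous on $C^1(\mathbb T)$. Schauder's fixed point theorem now gives $v_k$. Note that $h_k$ is H\"older continuous.

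\emph{Step 2: $v_k$ inherits the modulus $\omega$.} Fix $y\in\RR^n$, let $d=v_k(\cdot+y)-v_k$, and suppose that $m=\max d>\omega(H^\circ(y))$. At every maximum point $x$ of $d$ we have
$$\nabla v_k(x+y)=\nabla v_k(x),\qquad (g-v_k)(x+y)<(g-v_k)(x),$$
and thus $h_k(x+y)<h_k(x)$. By compactness, the last inequality holds on $\{d>m-\ep\}$ for some $\ep>0$. Testing the difference of the two equations with $\varphi=(d-m+\ep)_+$ gives
$$0\leq\int_{\mathbb T}\big[A(\nabla v_k(\cdot+y))-A(\nabla v_k)\big]\cdot\nabla\varphi\,dx=\int_{\mathbb T}\big[h_k(\cdot+y)-h_k\big]\varphi\,dx<0,$$
which is absurd. Hence
\begin{equation}\label{modv}
v_k(x+y)-v_k(x)\leq\omega(H^\circ(y)),\qquad\text{and in partic}\text{ular}\quad H(\nabla v_k)\leq1 .
\end{equation}

\emph{Step 3: the slope of $v_k$.} Let $\psi(t)=Lt+bt(2r-t)$ with $b>0$. Suppose that
$$v_k(x)-v_k(y)-\psi(H^\circ(x-y))$$
has a positive maximum over $\{H^\circ(x-y)\leq r\}$. By periodicity it is attained at some $(x,y)$. By \eqref{modv}, $t=H^\circ(x-y)$ lies in $(0,r)$. Therefore
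$$\nabla v_k(x)=\nabla v_k(y)=\xi:=\psi'(t)DH^\circ(x-y).$$
By \eqref{dual} and \eqref{modv}, we have $H(\xi)=\psi'(t)\in[\frac14,1]$ and $DH(\xi)=e:=(x-y)/t$. Thus $v_k$ is $C^2$ near $x$ and $y$, and $|h_k|\leq\lambda$ at both points.

Let $Z=D^2v_k(x)-D^2v_k(y)$. Moving $x$ and $y$ by the same vector shows that $Z\leq0$. Moving them to $x+\tau e$ and $y-\tau e$ shows that $Ze\cdot e\leq4\psi''=-8b$. Since $D^2H\geq0$, we have $D^2F(\xi)\geq(p-1)H(\xi)^{p-2}e\otimes e$. It follows that
$$-2\lambda\leq h_k(y)-h_k(x)=\operatorname{tr}(D^2F(\xi)Z)\leq-8b(p-1)\min\{1,4^{2-p}\}.$$
This is false for $b=C(p)\lambda$ with $C(p)$ large. For that $b$ we conclude that $H(\nabla v_k)\leq\psi'(0)=L+2br$.

\emph{Step 4: passage to the limit.} A subsequence of $v_k$ converges uniformly to a function $v$, which satisfies (i). Let $0\leq\zeta\in C_0^\infty(B\cap\{v<u\})$. On the support of $\zeta$ we have $\tanh(k(g-v_k))\to1$ uniformly. So, for large $k$, $h_k\geq0$ there and
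\begin{equation}\label{mass}
\int h_k\zeta\,dx=\int A(\nabla v_k)\cdot\nabla\zeta\,dx\leq C_\zeta .
\end{equation}
Test \eqref{aux} with $(v_k-v)\zeta$. Using \eqref{mass}, the uniform convergence of $v_k$ and the weak-$*$ convergence of $\nabla v_k$, we obtain
$$\int\zeta\,(A(\nabla v_k)-A(\nabla v))\cdot\nabla(v_k-v)\,dx\to0 .$$
As $A$ is strictly monotone, $\nabla v_k\to\nabla v$ in measure on $B\cap\{v<u\}$. The identity in \eqref{mass} and the bound $a_k\geq\lambda$ then give
$$\int A(\nabla v)\cdot\nabla\zeta\,dx\geq\lambda\int\zeta\,dx .$$
Moreover, \eqref{mass} shows that $\int_{\{H(\nabla v_k)\leq1/8\}}\zeta\,dx\leq2C_\zeta/k$ for large $k$. Hence $H(\nabla v)\geq\frac18$ a.e.\ on $B\cap\{v<u\}$. The set $B\cap\{v>u\}$ is treated in the same way.
\end{proof}

\section{Proof of Theorem \ref{main}}

We first combine Theorem \ref{comp} and Lemma \ref{repl} along a dyadic sequence of scales.

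\begin{lemma}\label{drop}
There is $\ep_0=\ep_0(n,p,\Lambda,s,c_0)>0$ with the following property. Let $H$ be regular and $s$-convex, and let $u\in C^1(B_1)$ solve \eqref{eq} in $B_1=B_1(0)$. If
$$H(\nabla u)\leq1,\qquad \int_{B_1}|u|\,dx\leq\ep_0,\qquad \|f\|_{L^{n,\theta}(B_1)}\leq\ep_0,$$
then $H(\nabla u(0))\leq\frac12$.
\end{lemma}

\begin{proof}
Write $\Phi=\Phi_f$. We take $\ep_0$ so small that $\Phi\leq1$. We assume that $f\neq0$; otherwise all terms containing $f$ are simply omitted. With $r_0\in(0,1)$ to be fixed, let
$$r_j=2^{-j}r_0,\qquad \rho_j=r_j^{1/2},\qquad R_0=\tfrac34,\qquad R_{j+1}=R_j-\rho_j .$$

\emph{Step 1: choice of parameters.} The function
$$\Gamma(t)=t\,\Phi(t)^{\theta-1}=t^\theta f^{**}(t^n)^{\theta-1}$$
is continuous and increases strictly from $0$ to $\infty$. As $\tau f^{**}(\tau)$ is nondecreasing, we also have $\Gamma(ct)\leq c^n\Gamma(t)$ for $c\geq1$. Define $t_j$ by $\Gamma(t_j)=r_j$. Then $t_{j+1}\leq2^{-1/n}t_j$. Put
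$$\lambda_j=f^{**}(t_j^n)+r_j^{-1+\frac1{4n}},\qquad \delta_j=r_j^{\frac1{4n}}+\Phi(t_j)^\theta+\frac1{r_j}\int_0^{t_j}\Phi^\gamma\,dt .$$
Since $r_jf^{**}(t_j^n)=\Phi(t_j)^\theta$, these choices give
\begin{equation}\label{par1}
\lambda_jr_j\leq\delta_j,\qquad \lambda_j\rho_j\geq r_0^{-1/4},\qquad (\lambda_j^n\rho_j)^{-\frac1{n-1}}\leq r_j^{1+\frac1{4n}},
\end{equation}
and also
\begin{equation}\label{par2}
\{t>0:f^{**}(t^n)\geq\lambda_j\}\subset(0,t_j).
\end{equation}

By \eqref{Phi} and the geometric decay of $t_j$, we have $\sum_j\Phi(t_j)^\theta\lesssim\|f\|^\theta_{L^{n,\theta}}$. Since $\gamma+1-\theta=\theta$, we also have
$$\sum_j\frac1{r_j}\int_0^{t_j}\Phi^\gamma\,dt=\int_0^\infty\Phi(t)^\gamma\sum_{j:\,r_j>\Gamma(t)}\frac1{r_j}\,dt\leq2\int_0^\infty\frac{\Phi(t)^\gamma}{\Gamma(t)}\,dt=2\|f\|_{L^{n,\theta}}^\theta .$$
Consequently
\begin{equation}\label{sum}
\sum_j\delta_j\lesssim r_0^{\frac1{4n}}+\ep_0^\theta .
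\end{equation}

\emph{Step 2: iteration.} Let $L_0=\frac14$ and $L_{j+1}=L_j+C_2\delta_j$, where $C_2=C_2(n,p,\Lambda,s,c_0)$ is determined below, independently of $r_0$ and $\ep_0$. By \eqref{sum}, we can choose first $r_0$ and then $\ep_0$ so that
$$r_0^{-1/4}\geq C_0,\qquad R_j\geq\tfrac12,\qquad L_j\leq\tfrac12\qquad\text{for all } j.$$
Since $|\nabla u|\leq\Lambda$, we have $\sup_{B_{3/4}}|u|\lesssim\ep_0^{1/(n+1)}$. So we may also assume that the oscillation of $u$ on $\overline B_{3/4}$ is at most $r_0/4$. We show by induction that
\begin{equation}\label{ind}
u(x)-u(y)\leq L_j\max\{H^\circ(x-y),r_j\},\qquad x,y\in\overline B_{R_j}.
\end{equation}

This holds for $j=0$. Suppose that it holds for some $j$. As $H(\nabla u)\leq1$, we may apply Lemma \ref{repl} on $B_{R_j}$ with $L=L_j$, $r=r_j$ and $\lambda=\lambda_j$. Let $v$ be the resulting function. For $x_0\in\overline B_{R_{j+1}}$, Theorem \ref{comp} applies in $B_{\rho_j}(x_0)$ to the pairs $(u,v)$ and $(-u,-v)$. In view of \eqref{par1} and \eqref{par2}, it gives
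$$|u-v|\leq Cr_j\delta_j\qquad\text{on }\overline B_{R_{j+1}}.$$
Moreover, $H(\nabla v)\leq L_j+C\delta_j$. Thus, for $x,y\in\overline B_{R_{j+1}}$,
$$u(x)-u(y)\leq(L_j+C\delta_j)H^\circ(x-y)+2Cr_j\delta_j\leq(L_j+5C\delta_j)\max\{H^\circ(x-y),r_{j+1}\}.$$
This is \eqref{ind} for $j+1$, with $C_2=5C$. Letting $j\to\infty$, we get $u(x)-u(0)\leq\frac12H^\circ(x)$ in $B_{1/2}$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that the balls are centered at the origin.

\emph{Step 1: regular norms.} Suppose that $H$ is regular and $u\in C^1(B_R)$. Let $R'=\frac34R$ and
$$N=\max_{|x|\leq R'}(R'-|x|)^{n+1}H(\nabla u(x)).$$
If $N>0$, let $x_0$ be a maximum point, and put
$$M=\tfrac32H(\nabla u(x_0)),\qquad \varrho=\big(1-(2/3)^{\frac1{n+1}}\big)(R'-|x_0|).$$
Then $H(\nabla u)\leq M$ in $B_\varrho(x_0)$. The function
$$\tilde u(x)=\frac{u(x_0+\varrho x)-c}{M\varrho}$$
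solves \eqref{eq} in $B_1$ with datum $\tilde f(x)=\varrho M^{1-p}f(x_0+\varrho x)$. It satisfies $H(\nabla\tilde u)\leq1$ and $H(\nabla\tilde u(0))=\frac23$. Hence one of the two smallness conditions of Lemma \ref{drop} must fail, that is,
$$\ep_0M\varrho^{n+1}<\int_{B_R}|u-c|\,dx\qquad\text{or}\qquad \ep_0M^{p-1}<\|f\|_{L^{n,\theta}(B_R)}.$$
In either case
$$N\lesssim\int_{B_R}|u-c|\,dx+R^{n+1}\|f\|_{L^{n,\theta}(B_R)}^{\frac1{p-1}},$$
which implies \eqref{mainest}.

\emph{Step 2: approximation of the norm.} Let $m=s$ if $s<\infty$, and $m=2$ otherwise. Let $\eta_k$ be smooth probability densities on the space of $n\times n$ matrices, with supports shrinking to the identity. Define
$$H_k(\xi)^m=\int H(T\xi)^m\eta_k(T)\,dT+\frac1k|\xi|^m .$$
Each $H_k$ is a norm, and $H_k/H\to1$ uniformly. In particular, \eqref{Lam} holds for $H_k$ with $2\Lambda$ when $k$ is large.

Near any $\xi_0\neq0$ we can write $\xi=E(\xi)\xi_0$, with $E(\xi)$ an invertible matrix depending smoothly on $\xi$. The substitution $T\mapsto TE(\xi)^{-1}$ then shows that $H_k$ is smooth away from the origin. Since $D^2(H_k^m)\geq k^{-1}D^2|\xi|^m>0$ there, $H_k$ is regular. Finally, if $s<\infty$, then \eqref{sconv} holds for each $H(T\,\cdot)$ and for the Euclidean norm. Hence it holds for $H_k$ with the same $c_0$.

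\emph{Step 3: approximation of the solution.} Minimizers need not be unique, so we add the usual penalty term. Let $f_k=\max\{-k,\min\{f,k\}\}$ and $\tau>0$. Let $u_k$ minimize
$$J_k(z)=\int_{B_R}\Big[\frac1pH_k(\nabla z)^p-f_kz+\tau\sqrt{1+(z-u)^2}\Big]dx$$
over $u+W^{1,p}_0(B_R)$. Denote by $J$ the same functional with $H$ and $f$ in place of $H_k$ and $f_k$.

The sequence $u_k$ is bounded in $W^{1,p}(B_R)$, and $f_k\to f$ in $L^n(B_R)$. So any weak limit $z$ of a subsequence satisfies
$$J(z)\leq\liminf J_k(u_k)\leq\lim J_k(u)=J(u).$$
As $u$ is a solution of \eqref{eq}, this forces $\int_{B_R}\sqrt{1+(z-u)^2}\,dx\leq|B_R|$, that is, $z=u$. Hence $u_k\to u$ in $L^1(B_R)$.

Now $u_k$ solves \eqref{eq} for the norm $H_k$, with a bounded datum whose absolute value is at most $|f|+\tau$. Thus $u_k\in C^1(B_R)$, and Step 1 gives
$$\|\nabla u_k\|_{L^\infty(B_{R/2})}\lesssim\frac1R\fint_{B_R}|u_k-c|\,dx+\big(\|f\|_{L^{n,\theta}(B_R)}+\tau R\big)^{\frac1{p-1}}.$$
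Letting $k\to\infty$ and then $\tau\to0$, we obtain \eqref{mainest}.
\end{proof}

\section{Proof of Theorem \ref{sharp}}

The solution is built from a linear function by raising its slope a little at a time, on a nested sequence of thin boxes.

Suppose first that $2\leq s\leq\infty$, and write $x=(x_1,x')$. Fix $\chi\in C_0^\infty((-1,1)^n)$ with $\chi=1$ on $[-\frac12,\frac12]^n$. For $k\geq k_0$, with $K$ and $k_0$ large, put
$$\delta_k=\frac1{k\log k},\qquad r_k=4^{-k},\qquad \rho_k=K\delta_k^{1-\frac2s}r_k,\qquad a_k=\prod_{k_0\leq i<k}(1+\delta_i),$$
$$Q_k=(-r_k,r_k)\times(-\rho_k,\rho_k)^{n-1},\qquad \chi_k(x)=\chi(x_1/r_k,x'/\rho_k).$$
Then $Q_{k+1}\subset\frac14Q_k$, and $a_k$ is comparable to $\log k$. In this section constants may depend on $K$ and $k_0$ once these have been fixed. Define
$$u(x)=x_1\Big(1+\sum_{k\geq k_0}a_k\delta_k\chi_k(x)\Big),\qquad u(0)=0 .$$
This function is continuous, and it is smooth away from the origin. On $Q_k\setminus Q_{k+1}$ we have
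$$u=a_kz,\qquad z=x_1+\delta_kx_1\chi_k .$$
In particular, $u=a_{k+1}x_1$ on $\frac12Q_k\setminus Q_{k+1}$. So $\nabla u$ is unbounded near the origin.

\emph{Step 1: size of the datum.} On $Q_k\setminus Q_{k+1}$ we have
$$|\partial_1z-1|\leq C\delta_k,\qquad |\nabla'z|\leq CK^{-1}\delta_k^{2/s},$$
with $C$ depending only on $\chi$. We fix $K$ and $k_0$ so that $\frac12\leq\partial_1z\leq2$ and $|\nabla'z|\leq\frac14$. For $i,j\geq2$ we also have
$$|\partial_{11}z|\leq C\frac{\delta_k}{r_k},\qquad |\partial_{1i}z|\leq C\frac{\delta_k^{2/s}}{r_k},\qquad |\partial_{ij}z|\leq C\frac{\delta_k^{4/s-1}}{r_k}.$$

The function $F$ is $C^2$ near the set $\{\frac12\leq\xi_1\leq2,\ |\xi'|\leq\frac14\}$. If $s=\infty$, it equals $\xi_1^p/p$ there. If $s<\infty$, its second derivatives on this set satisfy
$$|F_{11}|\leq C,\qquad |F_{1i}|\leq C|\xi'|^{s-1},\qquad |F_{ij}|\leq C|\xi'|^{s-2}\qquad(i,j\geq2).$$
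Define $f=-\dv(A(\nabla u))$ away from the origin. Then $f=0$ outside $Q_{k_0}$, and by homogeneity the bounds above give
$$|f|\leq b_k:=Ca_k^{p-1}\frac{\delta_k}{r_k}\qquad\text{on }Q_k\setminus Q_{k+1}.$$

The sequence $b_k$ is increasing, so $f^*(\tau)\leq b_k$ for $\tau\geq|Q_{k+1}|$. Moreover, by \eqref{theta},
$$b_k|Q_k|^{\frac1n}\leq Ca_k^{p-1}\delta_k^{1+(1-\frac2s)\frac{n-1}n}=Ca_k^{p-1}\delta_k^{1/\theta}.$$
Hence, for every $q>\theta$,
$$\int_0^\infty\big(\tau^{\frac1n}f^*(\tau)\big)^q\frac{d\tau}\tau\leq C\sum_k\big(b_k|Q_k|^{\frac1n}\big)^q\leq C\sum_k(\log k)^{(p-1)q}\,k^{-q/\theta}<\infty .$$

\emph{Step 2: $u$ is a solution across the origin.} As $|\nabla u|\leq C\log k$ on $Q_k\setminus Q_{k+1}$, we have $u\in W^{1,p}_{\rm loc}(\RR^n)$. Since $n\geq2$,
$$\int|A(\nabla u)|\,|\nabla\chi_k|\,dx\leq Ca_k^{p-1}\frac{|Q_k|}{\min\{r_k,\rho_k\}}\to0 .$$
Given $\varphi\in C_0^\infty(\RR^n)$, test with $(1-\chi_k)\varphi$ and let $k\to\infty$. This gives
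$$\int A(\nabla u)\cdot\nabla\varphi\,dx=\int f\varphi\,dx .$$
By density and the convexity of $F$, $u$ is a solution of \eqref{eq}.

\emph{Step 3: the case $1<s<2$.} Here $F$ is smooth near $(1,\dots,1)$. Take $\rho_k=r_k$, and replace the factor $x_1$ in the definition of $u$ by $x_1+\dots+x_n$. On $Q_k\setminus Q_{k+1}$ we then have $u=a_kz$, with
$$|\nabla z-(1,\dots,1)|\leq C\delta_k,\qquad |D^2z|\leq C\delta_k/r_k .$$
For $k_0$ large, it follows again that $|f|\leq b_k$ there, and now $b_k|Q_k|^{1/n}\leq Ca_k^{p-1}\delta_k$. The rest of the argument applies with $\theta=1$. The theorem is proved. \qed

\begin{remark}
Theorem \ref{main} concerns the boundedness of $\nabla u$. Its continuity cannot be expected for a general norm, as the solutions $x_1+\psi(x_2)$ of the introduction show. For $2$-convex norms we have proved the $L^{n,1}$ criterion, but we make no claim about the pointwise bound \eqref{Riesz}.
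\end{remark}

\end{document}
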